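\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\GG}{\mathbb G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\inv}{^{-1}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\St}{\mathrm{Stab}}
\newcommand{\unif}{\operatorname{unif}}

\begin{document}
\title[A trichotomy for automaton groups]{A trichotomy for automaton groups and the necessity of bireversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a trichotomy for groups generated by finite automata. Either the group has a subnormal subgroup that is a direct product of two infinite groups, or it has an infinite amenable commensurated subgroup, or the automaton is bireversible up to a finite subgroup and superfluous letters. In particular, every reduced automaton generating a non-abelian free group, or any torsion-free acylindrically hyperbolic group, restricts to a bireversible automaton generating the same group. We deduce that closed hyperbolic surface groups, mapping class groups in genus at least two, and $SL_n(\ZZ)$ and $\mathrm{Out}(F_n)$ for $n\geq 3$ are not automaton groups. We also exhibit a virtually free group that is not an automaton group.
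\end{abstract}
\maketitle

\section{Introduction}
Aleshin's three-state automaton~\cite{Aleshin} generates a free group of rank $3$, by a theorem of M.~Vorobets and Y.~Vorobets~\cite{VV1}. Glasner and Mozes~\cite{GM} had earlier obtained free automaton groups from lattices in products of trees, and after the work in~\cite{Nek,VV2,SVV} every finite rank is known to occur over a binary alphabet. The automata used for the non-abelian free groups are bireversible, and Steinberg, Vorobets and Vorobets~\cite{SVV} asked for one that is not.

There is a cheap way to spoil bireversibility. Add a letter that is fixed by every state and that sends all states to the same state. If the states form a free basis, the group does not change. The real question is whether anything else can happen. D'Angeli and Rodaro~\cite{DR} showed that a reduced automaton generating a non-abelian free group is bireversible in two cases: when the alphabet is binary and the action is level-transitive, and when the states form a free basis acting transitively on the alphabet. For reversible automata they showed that the dual has a bireversible component. They left the general transitive case open~\cite[Problem 6.16]{DR}. Their arguments use ranks of subgroups and Stallings foldings.

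Behind this lies the wider problem of which groups are automaton groups at all. The group $GL_n(\ZZ)$ embeds in an automaton group~\cite{BS}. Kapovich~\cite{Kap} constructed faithful self-similar actions of arithmetic lattices in semisimple Lie groups and asked whether these actions are ever finite-state. Obstructions are available for bireversible automata, since these give rise to symmetries of Cayley graphs~\cite{MNS,Fra,MSSW}. A general automaton has no such symmetries.

In this paper we show that only two phenomena allow an automaton group $G$ to avoid bireversibility. The first is a subnormal subgroup that is a direct product of two infinite groups, as in the Grigorchuk group. The second is an infinite amenable commensurated subgroup, as in the group of the odometer or in $\ZZ^n\rtimes GL_n(\ZZ)$. If neither occurs, then every automaton generating $G$ is bireversible up to a finite subgroup and superfluous letters (Theorem~\ref{trichotomy}). If $G$ is also torsion-free and the automaton is reduced, this just says that deleting some letters leaves a bireversible automaton that still generates $G$.

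For free groups, then, adding letters is the only way to lose bireversibility. This settles the questions from~\cite{SVV,DR}, for all alphabets and all generating sets. The theorem applies equally to acylindrically hyperbolic groups, to linear groups with almost simple Zariski closure and to groups with positive first $\ell^2$-Betti number.

It follows that many classical groups are not automaton groups. They include the irreducible lattices in semisimple Lie groups that are not virtually free, so Kapovich's question has a negative answer for all of these. They also include mapping class groups, $\mathrm{Out}(F_n)$ for $n\geq 3$, and a virtually free Coxeter group. The last example shows that the class of automaton groups is not closed under finite extensions.

The main step is Theorem~\ref{amenable}, which makes no assumption on the abstract group. It says that if the section homomorphisms have finite kernels, then the automaton is bireversible modulo an amenable commensurated subgroup. To prove it, we take sections along a random infinite word. This retracts $G$ onto a homogeneous metric space. We then use a Furstenberg boundary to show that the retraction is independent of the word, up to an amenable group of isometries.

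Section~2 fixes notation and explains what bireversibility modulo a subgroup means. Section~3 constructs the homogeneous space and the retractions. Section~4 contains the main theorems and their applications.

\section{Automaton groups}
General references for this section are~\cite{GNS,Nek}.

\subsection{Mealy automata and sections}
All automata are finite and invertible. Thus an automaton $\Ac$ has a finite set of states $Q$ and a finite alphabet $X$. Each state $q$ determines a permutation $x\mapsto q(x)$ of $X$ and a next state $q_x$ for each $x\in X$. The states act on $X^*$ by $q(xv)=q(x)q_x(v)$, and they generate the \emph{automaton group} $G=\GG(\Ac)$. This group is residually finite. We call $\Ac$ \emph{reduced} if distinct states act differently.

The \emph{section} $g_v\in G$ of $g\in G$ at $v\in X^*$ is defined by $g(vw)=g(v)g_v(w)$. Our point of view is that taking sections is a map from $G$ to itself. Put $\sigma_v(g)=g_v$, and let $\rho_g(h)=hg$ be the right translation. Maps are composed from right to left. The rules $g_{vw}=(g_v)_w$ and $(hg)_v=h_{g(v)}g_v$ become
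\begin{equation}\label{rules}
\sigma_{vw}=\sigma_w\sigma_v,\qquad \sigma_v\rho_g=\rho_{g_v}\sigma_{g(v)}.
\end{equation}
In particular,
\begin{equation}\label{quotient}
g_v(h_v)\inv=(gh\inv)_{h(v)}.
\end{equation}

Let $|g|$ be the word length with respect to the states and their inverses, and let $B_n=\{g\mid |g|\leq n\}$. We use the right-invariant metric $d(g,h)=|gh\inv|$. Each $\sigma_v$ maps $B_n$ into itself. By \eqref{quotient}, it does not increase distances.

The restriction of $\sigma_x$ to the stabilizer of a letter $x$ is a homomorphism $\varphi_x\colon\St(x)\to G$, called the \emph{section homomorphism}. Note that $\ker\varphi_{g(x)}=g(\ker\varphi_x)g\inv$. By an \emph{invariant subalphabet} we mean a non-empty $G$-invariant subset $Y$ of $X$. Then $Y^*$ is $G$-invariant, and deleting the other letters gives an automaton $\Ac|_Y$. Sections always remain elements of $G$, even if $G$ is not faithful on $Y^*$.

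\begin{lemma}\label{finitefibres}
If $\ker\varphi_y$ is finite for all $y\in Y$, then $\sigma_v$ has finite fibres for all $v\in Y^*$.
\end{lemma}
\begin{proof}
If $g_y=h_y$ and $g(y)=h(y)$, then $h\inv g\in\ker\varphi_y$. So the fibres of $\sigma_y$ have at most $|Y||\ker\varphi_y|$ elements. Now use \eqref{rules}.
\end{proof}

\subsection{Bireversible and almost bireversible automata}
The automaton $\Ac$ is \emph{reversible} if $q\mapsto q_x$ is a permutation of $Q$ for every $x\in X$. It is \emph{bireversible} if its inverse is reversible too. In that case an element with a trivial section is trivial, by the triviality criterion of~\cite{SVV}. We relax this property as follows.

\begin{definition}\label{almost}
Let $Y$ be an invariant subalphabet. A subgroup $P\leq G$ is \emph{$Y$-stable} if
\[g_y\in P\iff g\in P\qquad\text{for all } g\in G,\ y\in Y.\]
We call $\Ac$ \emph{almost bireversible} if there is an invariant subalphabet $Y$ such that $G$ acts on $Y^*$ with finite kernel and $G$ has a finite $Y$-stable subgroup.
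\end{definition}

\begin{lemma}\label{cosets}
If $P$ is $Y$-stable and $v\in Y^*$, then $Pg\mapsto Pg_v$ is a well-defined permutation of $P\backslash G$.
\end{lemma}
\begin{proof}
The map is well defined and injective by \eqref{quotient}. It is onto because it preserves each of the finite sets $\{Pg\mid g\in B_n\}$.
\end{proof}

The next proposition justifies the terminology.

\begin{proposition}\label{genuine}
Let $\Ac$ be almost bireversible, with $Y$ as in Definition~\ref{almost}.
\begin{enumerate}
\item If $G$ is torsion-free and $\Ac$ is reduced, then $\Ac|_Y$ is bireversible and $G$ acts faithfully on $Y^*$.
\item If $G$ has no non-trivial finite normal subgroup, then $G$ is isomorphic to the group of a bireversible automaton over $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
In both cases $G$ is faithful on $Y^*$. Let $P$ be a finite $Y$-stable subgroup. In case (1) we have $P=1$, so each $\sigma_y$ with $y\in Y$ is injective on $G$. In particular it is injective on $Q$ and on $Q\inv$, as required.

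In case (2), the group $\ker\varphi_y\leq P$ is finite and has finitely many conjugates. By Dietzmann's lemma its normal closure is finite, so $\varphi_y$ is injective. Hence the action of $P$ on $Y\times P$ given by $g\cdot(y,p)=(g(y),g_yp)$ is free. Its orbits form a partition of $Y\times P$ into blocks of size $|P|$, and so do the sets $\{y\}\times P$. By K\"onig's theorem these partitions have a common transversal $\{(y,p_y)\mid y\in Y\}$. Define new sections by
\[g'_y=p_{g(y)}\inv\, g_y\, p_y.\]
They satisfy $(hg)'_y=h'_{g(y)}g'_y$, so they define a new action of $G$ on $Y^*$. Its kernel is a normal subgroup that fixes $Y$ and is closed under $g\mapsto p_y\inv g_yp_y$. The kernel is therefore closed under $g\mapsto g_y$, and so it is trivial.

The finite symmetric generating set $PB_1P$ is closed under the new sections. It is thus the state set of an automaton that generates $G$ and is its own inverse. It remains to see that $g\mapsto g'_y$ is injective. As in \eqref{quotient}, it is enough to show that $g'_y=1$ implies $g=1$. If $g'_y=1$, then $g_y\in P$, so $g\in P$ and $g\cdot(y,p_y)=(g(y),p_{g(y)})$. The choice of transversal gives $g(y)=y$, and freeness gives $g=1$.
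\end{proof}

Suppose that $\Ac$ is almost bireversible, and fix $Y$ and $P$. The \emph{coset graph} $\Gamma$ has vertex set $P\backslash G$. Two distinct cosets are adjacent if they contain elements at distance $1$. This graph is connected and locally finite, and $G$ acts on it vertex-transitively with finite stabilizers. For bireversible automata, the idea of the next lemma is found in~\cite{Fra,MSSW}.

\begin{lemma}\label{orbits}
Let $H_0$ be the stabilizer of the vertex $P$ in $\Aut(\Gamma)$. For every $C$, only finitely many vertices of $\Gamma$ have an $H_0$-orbit of size at most $C$.
\end{lemma}
\begin{proof}
The permutations in Lemma~\ref{cosets} fix $P$ and send edges to edges. Since $\Gamma$ is regular of finite degree, they belong to $H_0$. So if the orbit of $Pg$ has size at most $C$, then $g$ has at most $C|P|$ sections at words in $Y^*$. Only finitely many transformations of $Y^*$ are computed by automata with at most $C|P|$ states, and $G$ acts on $Y^*$ with finite kernel.
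\end{proof}

\section{The cast of characters}
Fix an automaton $\Ac$ and an invariant subalphabet $Y$. In this section we attach to them a subset $I$ of $G$, a locally compact group $L$ acting transitively on $I$, and a family of retractions of $G$ onto $I$. The starting point is the use of maps of minimal rank, which is familiar from finite semigroup theory.

\subsection{The monoid of section maps}
Let $\Sigma$ be the closure of $\{\sigma_v\mid v\in Y^*\}$ under pointwise convergence. Every element of $\Sigma$ agrees on any given ball with some $\sigma_v$. So $\Sigma$ is a profinite monoid of maps that preserve each $B_n$ and do not increase distances. Passing to the limit in \eqref{rules}, we see that
\[M=\{\rho_g\sigma\mid g\in G,\ \sigma\in\Sigma\}\]
is also a monoid. The elements of $M$ that fix $1$ are precisely those of $\Sigma$.

Let $r_n$ be the least value of $|\sigma(B_n)|$ for $\sigma\in\Sigma$. A word $v\in Y^*$ is \emph{$n$-minimal} if $|\sigma_v(B_n)|=r_n$. Such words exist, and a word with an $n$-minimal factor is $n$-minimal. By compactness,
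\[\Sigma_0=\{\sigma\in\Sigma\mid |\sigma(B_n)|=r_n\text{ for all }n\}\]
is a non-empty closed ideal of $\Sigma$. The minimality of $r_n$ gives:
\begin{equation}\label{injective}
\text{if $\sigma\in\Sigma_0$ and $\tau\in\Sigma$, then $\tau$ is injective on $\sigma(G)$.}
\end{equation}
For $\sigma\in\Sigma_0$, the powers $\sigma^{k!}$ converge to an idempotent. Fix an idempotent $e\in\Sigma_0$ and put $I=e(G)$, with the metric induced from $G$. Note that $1\in I$.

\subsection{Sheets}
A \emph{sheet} is a map $s\colon I\to G$ that is the restriction of an element of $M$. It is \emph{based} if $s(1)=1$. The based sheets are the restrictions of elements of $\Sigma$. They form a compact metrizable space $\Sc$, which contains the inclusion $\iota$. Every sheet can be written as $s=\rho_{s(1)}[s]$ with a unique $[s]\in\Sc$.

Let $L$ be the set of sheets with image in $I$, and let $U=L\cap\Sc$. If $s$ is a sheet and $a\in L$, then $sa$ is a sheet and $es\in L$. In particular $L$ is a monoid. We give it the topology of pointwise convergence.

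\begin{lemma}\label{groupL}
The monoid $L$ is a second countable, locally compact group of isometries of $I$. It acts transitively, and the stabilizer of $1$ is the compact open subgroup $U$.
\end{lemma}
\begin{proof}
By \eqref{injective}, each $u\in U$ is injective, so it permutes each finite set $I\cap B_n$. Thus $U$ is a compact submonoid of a profinite group, and hence a group. Given $a\in L$, let $b=e\rho_{a(1)\inv}|_I$. Then $ba\in U$, so $a$ has a left inverse in $L$. It follows that $L$ is a group. Neither $a$ nor $a\inv$ increases distances, so $a$ is an isometry. For $i\in I$, the element $e\rho_i|_I$ sends $1$ to $i$. Finally, $U$ is compact, open and of countable index.
\end{proof}

\begin{lemma}\label{measure}
There is a probability measure $m$ on $\Sc$ that has full support and is invariant under $s\mapsto[sa]$ for every $a\in L$.
\end{lemma}
\begin{proof}
Consider the Markov chain on $\Sc$ that moves from $s$ to $\sigma_ys$, with $y$ uniform in $Y$. Restricting sheets to $I\cap B_n$ gives a finite Markov chain. This finite chain is irreducible. Indeed, for $s,s'\in\Sc$ the map $\tau=s'(es)\inv e$ lies in $\Sigma$ and satisfies $\tau s=s'$, and $\tau$ agrees with some $\sigma_v$ on $B_n$.

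So each finite chain has a unique stationary distribution, which is positive. These distributions are compatible and define a measure $m$ of full support on $\Sc$. Moreover, for every $s\in\Sc$, the laws of $\sigma_vs$ with $v$ uniform in $Y^k$ converge to $m$ in the Ces\`aro sense as $k\to\infty$.

Let $a\in L$ and $g=a(1)$. By \eqref{rules},
\[[\sigma_v\iota a]=[\sigma_v\rho_g[a]]=\sigma_{g(v)}[a].\]
If $v$ is uniform in $Y^k$, then so is $g(v)$. Hence the continuous map $s\mapsto[sa]$ takes the law of $\sigma_v\iota$ to the law of $\sigma_v[a]$. Both sequences of laws have Ces\`aro limit $m$.
\end{proof}

\subsection{Random retractions}
Give $Y^\omega$ the uniform product measure, which is $G$-invariant. Write $\xi_k$ for the prefix of length $k$ of $\xi\in Y^\omega$, and $g\xi$ for the image of $\xi$ under $g$. Let $\Omega$ be the set of $\xi$ such that $g\xi$ has an $n$-minimal prefix for all $g\in G$ and all $n$. Almost every sequence contains every word, so $\Omega$ has full measure. It is invariant under $G$ and under the maps $\xi\mapsto y\xi$ with $y\in Y$.

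Let $F_k(\xi,g)$ be the fibre of $\sigma_{\xi_k}$ that contains $g$. By \eqref{rules}, these sets increase with $k$, and
\begin{equation}\label{fibres}
F_k(\xi,hg)=F_k(g\xi,h)\,g.
\end{equation}
Write $g\sim_\xi h$ if $h\in F_k(\xi,g)$ for some $k$.

\begin{lemma}\label{retraction}
Let $\xi\in\Omega$. Each $g\in G$ is $\sim_\xi$-equivalent to a unique point $e_\xi(g)\in I$. The map $e_\xi$ belongs to $\Sigma$ and depends continuously on $\xi\in\Omega$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a limit point of the sequence $\sigma_{\xi_k}$. Then $\sigma\in\Sigma_0$, and its fibres are the $\sim_\xi$-classes. By \eqref{injective}, the element $e_\xi=(e\sigma|_I)\inv e\sigma$ of $\Sigma$ has the same fibres. It is a retraction onto $I$, which proves the first assertion.

If $\xi_k$ is $n$-minimal, then the restriction of $\sim_\xi$ to $B_n$ is the fibre relation of $\sigma_{\xi_k}$. Since $e_\xi$ preserves $B_n$, its restriction to $B_n$ depends only on $\xi_k$.
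\end{proof}

For $g\in G$ and $\xi\in\Omega$, put $\alpha(g,\xi)=e_\xi\rho_g|_I\in L$. By \eqref{fibres} we have $hg\sim_\xi e_{g\xi}(h)g$ for all $h\in G$. In other words,
\begin{equation}\label{cocycle}
e_\xi\rho_g=\alpha(g,\xi)\,e_{g\xi}.
\end{equation}
Similarly, $g\sim_{y\xi}h$ implies $g_y\sim_\xi h_y$, and therefore
\begin{equation}\label{prefix}
e_\xi\sigma_y=u\,e_{y\xi},\qquad\text{where } u=e_\xi\sigma_y|_I\in U.
\end{equation}

\subsection{The boundary}
Let $Z$ be the Furstenberg boundary of $L$. This is a compact Hausdorff space on which $L$ acts continuously. We use two facts about it.
\begin{itemize}
\item The action is minimal and strongly proximal. That is, the weak$^*$ closure of the orbit of any probability measure on $Z$ contains all point masses.
\item The kernel $N$ of the action is the amenable radical of $L$~\cite{Fur}. In particular, $N$ is a closed amenable normal subgroup.
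\end{itemize}
Choose a $U$-invariant probability measure $\mu$ on $Z$. For $i\in I$ put $\mu_i=a\mu$, where $a\in L$ is any element with $a(1)=i$. Then $\mu_{a(i)}=a\mu_i$ for all $a\in L$ and $i\in I$.

\section{Bireversibility results}
Recall that a subgroup $P\leq G$ is \emph{commensurated} if $P\cap gPg\inv$ has finite index in $P$ for all $g\in G$. Equivalently, every double coset $PgP$ is a finite union of right cosets.

\subsection{Bireversibility modulo an amenable subgroup}
We keep the notation of Section~3. Throughout this subsection we assume that $\ker\varphi_y$ is finite for all $y\in Y$. By Lemma~\ref{finitefibres}, the sets $F_k(\xi,g)$ are then finite.

The next proposition is the heart of the paper. The use of barycentres against strong proximality was suggested by the work of Bader, Duchesne and L\'ecureux~\cite{BDL} on amenable invariant random subgroups.

\begin{proposition}\label{key}
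For all $g\in G$ and $\xi,\zeta\in\Omega$, one has $\alpha(g,\zeta)\alpha(g,\xi)\inv\in N$.
\end{proposition}
\begin{proof}
We first average over the fibres belonging to $\xi$, and read the result through $\zeta$. Define probability measures on $Z$ by
\[\theta_k(\xi,\zeta,g)=\frac1{|F_k(\xi,g)|}\sum_{h\in F_k(\xi,g)}\mu_{e_\zeta(h)}.\]
By \eqref{fibres} and \eqref{cocycle}, we have $\theta_k(\xi,\zeta,hg)=\alpha(g,\zeta)\,\theta_k(g\xi,g\zeta,h)$. For a sheet $s$ and a point $i\in I$, put
\[\kappa_{k,i}(\xi,\zeta,s)=(e_\zeta s)\inv\,\theta_k(\xi,\zeta,s(i)).\]
This makes sense because $e_\zeta s\in L$, and it is continuous in $(\xi,\zeta,s)$. For $g\in G$ and $a\in L$ we have
\begin{align}
\kappa_{k,i}(\xi,\zeta,\rho_gs)&=\kappa_{k,i}(g\xi,g\zeta,s),\label{kappa1}\\
\kappa_{k,a(i)}(\xi,\zeta,s)&=a\,\kappa_{k,i}(\xi,\zeta,sa).\label{kappa2}
\end{align}
The first identity uses \eqref{cocycle} once more, and the second follows from the definition.

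Let $\xi,\zeta\in\Omega$ and $s,s'\in\Sc$ be independent random variables, with $\xi,\zeta$ uniform and $s,s'$ of law $m$. Consider the barycentres
\[\beta_{k,i}=\EE\,\kappa_{k,i}(\xi,\zeta,s).\]
By \eqref{kappa1}, replacing $sa$ by $[sa]$ does not change the average over $\xi$ and $\zeta$ of the right-hand side of \eqref{kappa2}. Lemma~\ref{measure} therefore gives
\begin{equation}\label{beta}
\beta_{k,a(1)}=a\,\beta_{k,1}\qquad\text{for all }a\in L.
\end{equation}

Suppose now that $t_0=\alpha(g_0,\zeta_0)\alpha(g_0,\xi_0)\inv\notin N$ for some $g_0\in G$ and some sequences $\xi_0,\zeta_0\in\Omega$. The sheet $s_0=\rho_{g_0}\alpha(g_0,\xi_0)\inv$ satisfies
\[e_{\xi_0}s_0=\mathrm{id},\qquad e_{\zeta_0}s_0=t_0.\]
From now on let $g=s_0(1)$. Then $s_0=\rho_g[s_0]$ and $e_{\xi_0}(g)=1$.

We next construct a random sheet through $g$ that $e_\xi$ cannot distinguish from $s$. Let $E$ be the event that $e_\xi(g)=1$. It is open in $\Omega^2\times\Sc^2$. On $E$ define
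\[u=(e_\xi\rho_gs')\inv(e_\xi s)\in U,\qquad \tilde s=\rho_gs'u,\qquad t=(e_\zeta s)\inv(e_\zeta\tilde s)\in L.\]
These random variables have three properties.

(a) We have $e_\xi\tilde s=e_\xi s$. Thus $\tilde s(i)\sim_\xi s(i)$ for every $i\in I$.

(b) Conditionally on $(\xi,\zeta)$ with $e_\xi(g)=1$, the sheet $s'u$ has law $m$. Indeed, $m$ is $U$-invariant, so for fixed $\xi,\zeta,s'$ the element $e_\xi s$ is Haar distributed in $U$. Hence $u$ is Haar distributed and conditionally independent of $s'$. Now use the $U$-invariance of $m$ again.

(c) There are a non-empty open set $V\subseteq Z$ and an event $E'\subseteq E$ of probability $p>0$ on which $tV\cap V=\emptyset$. Indeed, $t_0$ moves a point of $Z$, so there is a non-empty open $V$ that is moved off itself by all elements near $t_0$. The function $t$ is continuous on $E$, and its value at $(\xi_0,\zeta_0,\iota,[s_0])$ is $t_0$. Finally, all our measures have full support.

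Put $\varepsilon=p/6$. Choose a continuous $f\colon Z\to[0,1]$ that vanishes outside $V$ and takes the value $1$ somewhere. Let $\beta$ be a cluster point of the sequence $\beta_{k,1}$. There is an $a\in L$ with $\int f\,d(a\beta)>1-\varepsilon$. Put $i=a(1)$. By \eqref{beta},
\begin{equation}\label{concentrated}
\int f\,d\beta_{k,i}>1-\varepsilon
\end{equation}
for infinitely many $k$. By (a), we may fix such a $k$ so large that $F_k(\xi,\tilde s(i))=F_k(\xi,s(i))$ on $E$, outside an event of probability at most $\varepsilon$.

Write $\kappa=\kappa_{k,i}(\xi,\zeta,s)$ and $\tilde\kappa=\kappa_{k,i}(\xi,\zeta,\tilde s)$. By \eqref{concentrated},
\[\EE\Big(1-\int f\,d\kappa\Big)<\varepsilon,\qquad \EE\Big(1_E\cdot\Big(1-\int f\,d\tilde\kappa\Big)\Big)<\varepsilon,\]
where the second inequality also uses (b) and \eqref{kappa1}. By Markov's inequality, both $\kappa(V)>1/2$ and $\tilde\kappa(V)>1/2$ hold on $E$, outside an event of probability at most $4\varepsilon$.

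Since $5\varepsilon<p$, some outcome in $E'$ avoids both exceptional events. For this outcome $\theta_k(\xi,\zeta,\tilde s(i))=\theta_k(\xi,\zeta,s(i))$, and so $\kappa=t\tilde\kappa$. Then $\kappa$ gives mass greater than $1/2$ to each of the disjoint sets $V$ and $tV$, a contradiction.
\end{proof}

Since $e_\xi(g)=\alpha(g,\xi)(1)$, Proposition~\ref{key} shows that the $N$-orbit of $e_\xi(g)$ does not depend on $\xi$. Denote this orbit by $\pi(g)$. Put $O=\pi(1)\subseteq I$ and
\[P=\{g\in G\mid \pi(g)=O\}.\]

\begin{lemma}\label{Pstable}
The set $P$ is a commensurated, $Y$-stable subgroup of $G$.
\end{lemma}
\begin{proof}
The group $L$ permutes the $N$-orbits, and \eqref{cocycle} gives $\pi(hg)=\alpha(g,\xi)\pi(h)$. So the partition of $G$ into fibres of $\pi$ is invariant under right translations. Hence $P$ is a subgroup, and the fibres are its right cosets.

By \eqref{prefix}, we have $\pi(g_y)=u\pi(g)$ for some $u\in U$. As $uO=O$, the subgroup $P$ is $Y$-stable.

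Let $g\in B_n$ and $p\in P$. The point $e_\xi(gp)$ is within distance $n$ of $e_\xi(p)\in O$. Since $N$ acts by isometries, the orbit $\pi(gp)$ meets $B_n$. Thus $\pi$ takes only finitely many values on $gP$, and $PgP$ is a finite union of right cosets.
\end{proof}

\begin{lemma}\label{Pamenable}
The group $P$ is amenable.
\end{lemma}
\begin{proof}
The open subgroup $NU$ of $L$ is amenable and acts transitively on $O$. By Reiter's condition, there are probability measures $\eta_n$ on $O$ with $\|a\eta_n-\eta_n\|_1\to0$ for every $a\in NU$. Write $\unif F$ for the uniform measure on a finite set $F$. If $i\in O$, then $F_k(\xi,i)\subseteq P$. So
\[\nu_{n,k}=\int_\Omega\sum_{i\in O}\eta_n(i)\,\unif F_k(\xi,i)\,d\xi\]
is a probability measure on $P$.

Let $p\in P$. Substituting $p\xi$ for $\xi$ and using \eqref{fibres}, we find that the right translate of $\nu_{n,k}$ by $p$ is
\[\nu_{n,k}\,p=\int_\Omega\sum_{i\in O}\eta_n(i)\,\unif F_k(\xi,ip)\,d\xi.\]
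For fixed $\xi$ and $i$, we have $F_k(\xi,ip)=F_k(\xi,\alpha(p,\xi)(i))$ when $k$ is large. Dominated convergence gives
\[\limsup_{k\to\infty}\|\nu_{n,k}\,p-\nu_{n,k}\|_1\leq\int_\Omega\|\alpha(p,\xi)\eta_n-\eta_n\|_1\,d\xi.\]
Now $\alpha(p,\xi)(1)\in O$, so $\alpha(p,\xi)\in NU$. Hence the right-hand side tends to $0$ as $n\to\infty$, and $P$ satisfies Reiter's condition.
\end{proof}

The two lemmas together give our first main result.

\begin{theorem}\label{amenable}
Let $G$ be an automaton group, and let $Y$ be an invariant subalphabet such that $\varphi_y$ has finite kernel for all $y\in Y$. Then $G$ has an amenable commensurated subgroup $P$ such that
\[g_y\in P\iff g\in P\qquad\text{for all } g\in G,\ y\in Y.\]
\end{theorem}

For instance, suppose that all section homomorphisms have finite kernels and that every state has a trivial section. Then every state lies in $P$, and so $G$ is amenable. Compare~\cite[Theorem A]{DR}, which rules out non-abelian free groups for transitive automata in which every state has a trivial section.

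\subsection{The trichotomy}
It remains to dispose of the letters at which the section homomorphism has infinite kernel. Intersecting such kernels is a known device~\cite{Kap,DR}. The additional point here is that these letters can be deleted while keeping the kernel of the action finite.

Let $\Cc$ be the class of infinite groups with the following two properties:
\begin{itemize}
\item no subnormal subgroup is a direct product of two infinite groups;
\item every amenable commensurated subgroup is finite.
\end{itemize}
The second property is condition (CAF) of Bader, Furman and Sauer~\cite{BFS}.

\begin{lemma}\label{intersect}
Let $G\in\Cc$ be residually finite, and let $K$ be a normal subgroup of $G$. Then any finitely many infinite normal subgroups of $K$ have infinite intersection.
\end{lemma}
\begin{proof}
It suffices to treat two such subgroups $A$ and $B$. If $A\cap B$ were finite, some finite index normal subgroup $G_0$ of $G$ would meet it trivially. Then $(A\cap G_0)\times(B\cap G_0)$ would be a normal subgroup of $K$, contrary to $G\in\Cc$.
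\end{proof}

\begin{proposition}\label{deleting}
If $G=\GG(\Ac)$ belongs to $\Cc$, then $\Ac$ is almost bireversible.
\end{proposition}
\begin{proof}
Let $Y$ be the set of letters $x$ for which $\ker\varphi_x$ is finite. It is $G$-invariant. Let $G_1$ be the subgroup fixing every letter, and put
\[R=G_1\cap\bigcap_{x\in X\setminus Y}\ker\varphi_x.\]
Then $R$ is normal in $G$. It is infinite, by Lemma~\ref{intersect} applied to $G_1$. If $Y$ were empty, $R$ would be trivial. So $Y$ is an invariant subalphabet. Theorem~\ref{amenable} provides a $Y$-stable subgroup $P$, which is finite because $G\in\Cc$.

Let $K$ be the kernel of the action of $G$ on $Y^*$, and suppose that $K$ is infinite. The union $W$ of the finite normal subgroups of $K$ is a locally finite normal subgroup of $G$, so it is finite. By Lemma~\ref{intersect}, the group $K\cap R$ is infinite. Choose a finite set $T\subseteq K\cap R$ with $|T|>|P||W|$, and choose $n$ with $T\subseteq B_n$.

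Let $v\in Y^*$. Then $\sigma_v$ restricts to an endomorphism of $K$, so
\[K_v=\{k\in K\mid k_v\in R\}\]
is a normal subgroup of $K$. We claim that $K_v$ meets the finite set $D=(K\cap B_{2n})\setminus W$, which does not depend on $v$.

By Lemma~\ref{cosets}, the map $\sigma_v$ permutes the cosets $Pk$ with $k\in K\cap B_n$. So for each $t\in T$ there are $k(t)\in K\cap B_n$ and $p(t)\in P$ with $\sigma_v(k(t))=p(t)t$. More than $|W|$ of the elements $t$ have the same $p(t)$, and the corresponding $k(t)$ are distinct. Two of them, say $t$ and $t'$, therefore satisfy $k(t)\inv k(t')\in D$. The section of this element at $v$ is $t\inv t'\in R$, which proves the claim.

Every element of $D$ has infinite normal closure in $K$. By Lemma~\ref{intersect}, some $k\neq1$ lies in all these normal closures. By the claim, $k\in K_v$ for all $v\in Y^*$. Now $k$ fixes $Y^*$, and every other word has the form $vxw$ with $v\in Y^*$ and $x\in X\setminus Y$. Since $k_v\in R$, we get $k(vxw)=v\,k_v(xw)=vxw$. So $k=1$, a contradiction.
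\end{proof}

We have proved the following theorem.

\begin{theorem}[Trichotomy]\label{trichotomy}
Let $G$ be the group generated by a finite invertible automaton $\Ac$. Then at least one of the following holds:
\begin{enumerate}
\item some subnormal subgroup of $G$ is a direct product of two infinite groups;
\item $G$ has an infinite amenable commensurated subgroup;
\item $\Ac$ is almost bireversible.
\end{enumerate}
\end{theorem}

Known results show that the first two alternatives fail for large families of groups; compare~\cite{BFS}.

\begin{proposition}\label{classC}
The class $\Cc$ contains:
\begin{enumerate}
\item the acylindrically hyperbolic groups;
\item the countable groups with non-zero first $\ell^2$-Betti number;
\item the linear groups over finitely generated fields whose Zariski closure has almost simple identity component.
\end{enumerate}
It also contains every group that has a finite index subgroup in $\Cc$.
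\end{proposition}
\begin{proof}
It is enough to know two facts about each family. It is closed under passing to infinite commensurated subgroups, and hence to infinite subnormal subgroups. Its members are neither amenable nor direct products of two infinite groups. For (1) these facts are in~\cite{Osin}. For (2) they follow from~\cite[Section 5]{PT}, together with the vanishing of the first $\ell^2$-Betti number for amenable groups and for such products.

In case (3), the identity component of the Zariski closure of a commensurated subgroup is normalized by the whole group. If the subgroup is infinite, this component is therefore the full almost simple group. In particular, two infinite normal subgroups cannot commute, and solvable normal subgroups are finite. By the Tits alternative~\cite{Tits}, an amenable member of the family would then be locally finite. But periodic linear groups over finitely generated fields have finite exponent, and so do their Zariski closures.

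For the last assertion, intersect an offending subgroup, or its two factors, with the finite index subgroup.
\end{proof}

Combining Propositions~\ref{deleting} and~\ref{genuine}, we obtain:

\begin{corollary}\label{free}
Suppose that $G=\GG(\Ac)$ belongs to $\Cc$; for example, $G$ may be a non-abelian free group.
\begin{enumerate}
\item If $G$ is torsion-free and $\Ac$ is reduced, then there is an invariant subalphabet $Y$ such that $\Ac|_Y$ is bireversible and $G$ acts faithfully on $Y^*$. If moreover $G$ is transitive on the alphabet, then $\Ac$ itself is bireversible.
\item If $G$ has no non-trivial finite normal subgroup, then $G$ is generated by some bireversible automaton.
\end{enumerate}
\end{corollary}

This has a bearing on the freeness problem of~\cite{GNS}. Given $\Ac$ with at least two states, one can compute the union $Y$ of those orbits of letters on which $\Ac$ is bireversible. By Corollary~\ref{free}, the states of $\Ac$ form a free basis if and only if $Y\neq\emptyset$ and the states of $\Ac|_Y$ form a free basis. So the problem of recognizing free bases reduces to the bireversible case. We do not know whether that case is decidable.

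\subsection{Groups that are not automaton groups}
Following Margolis, Shepherd, Stark and Woodhouse~\cite{MSSW}, call a finitely generated group \emph{graphically discrete} if, whenever it acts properly and cocompactly on a connected locally finite graph $\Gamma$, the group $\Aut(\Gamma)$ has a compact open normal subgroup. This property clearly passes to finite index overgroups.

\begin{theorem}\label{nonexamples}
No graphically discrete group in $\Cc$ is an automaton group. In particular, no automaton group has a finite index subgroup isomorphic to one of the following:
\begin{enumerate}
\item an irreducible lattice in a non-trivial connected centre-free semisimple real Lie group without compact factors, other than a non-uniform lattice in $PSL_2(\mathbb R)$;
\item the mapping class group of a closed orientable surface of genus at least $2$;
\item $\mathrm{Out}(F_n)$ with $n\geq3$.
\end{enumerate}
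Thus $SL_n(\ZZ)$ and $GL_n(\ZZ)$ for $n\geq3$, and the fundamental groups of closed hyperbolic manifolds of dimension at least $2$, are not automaton groups.
\end{theorem}
\begin{proof}
Let $G=\GG(\Ac)\in\Cc$ be graphically discrete. By Proposition~\ref{deleting} we may form the coset graph $\Gamma$, which is infinite. Take a compact open normal subgroup of $\Aut(\Gamma)$. Its orbits all have the same finite size, and it meets $H_0$ in a subgroup of finite index. So the $H_0$-orbits have bounded size, contrary to Lemma~\ref{orbits}.

The groups in (1)--(3) are graphically discrete, by work of Bader--Furman--Sauer, Kida and Guirardel--Horbez; see~\cite[Section 1.2]{MSSW}. Those in (2) and (3) are acylindrically hyperbolic~\cite{Osin}. A lattice as in (1) is finitely generated, and it projects injectively onto a Zariski dense subgroup of any simple factor. So Proposition~\ref{classC} applies in each case.
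\end{proof}

We end with an example much closer to the free groups.

\begin{theorem}\label{coxeter}
The virtually free Coxeter group
\[G=\langle a,b,c,d\mid a^2,\ b^2,\ c^2,\ d^2,\ (ab)^2,\ (bc)^2,\ (cd)^5\rangle\]
is not an automaton group. Consequently, a finite extension of an automaton group need not be an automaton group.
\end{theorem}
\begin{proof}
The group is an amalgam of finite groups,
\[G=\langle a,b\rangle*_{\langle b\rangle}\langle b,c\rangle*_{\langle c\rangle}\langle c,d\rangle.\]
Its Bass--Serre tree $T_0$ has vertices of degrees $2$, $4$ and $5$. So $G$ has a non-abelian free normal subgroup of finite index, and $G\in\Cc$. That free subgroup is an automaton group~\cite{SVV}, so the second assertion follows from the first.

Suppose that $G$ is an automaton group. Form the coset graph $\Gamma$ and put $H=\Aut(\Gamma)$. Since $\Gamma$ is quasi-isometric to a tree, $H$ acts cocompactly and without inversions on a locally finite tree $T$, with compact open stabilizers~\cite{KM}. We may assume that $T$ has no leaves. Then $G$ acts minimally and cocompactly on $T$, with finite stabilizers.

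The $G$-trees $T$ and $T_0$ have the same elliptic subgroups, namely the finite ones. Moreover, $T_0$ is strongly slide-free: it is minimal, and if two edges at a vertex have nested stabilizers, then they lie in one orbit of the vertex stabilizer. By Forester's deformation and rigidity theorems~\cite[Theorems 1.1 and 1.2]{For}, $T_0$ is the only reduced cocompact $G$-tree with these elliptic subgroups. So $T_0$ is obtained from $T$ by equivariantly collapsing subtrees, which are finite.

Consider a vertex of $T_0$ of degree $k$. Its preimage in $T$, together with the $k$ outgoing edges, is a finite tree with $k$ leaves. All degrees in this finite tree are at most $k$. When $k=5$, an element of order $5$ permutes the leaves cyclically, so the finite tree is a subdivided star with a centre of degree $5$.

Deleting the vertices of degree $5$ from $T_0$ leaves the translates of the axis of $ac$. Hence, when we delete the vertices of degree $5$ from $T$, each component contains exactly one bi-infinite line. These lines are the $G$-translates of the axis $\ell$ of $ac$ in $T$. In particular they are pairwise disjoint, and every automorphism of $T$ permutes them.

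The compact open subgroup $H_0$ fixes a vertex $o$ of $T$, and it has finite index in the stabilizer $H_o$. Only finitely many of our lines pass at a given distance from $o$, so the $H_0$-orbit of $\ell$ is finite. Let $\gamma\in H$ be a power of $ac$. All points of the orbit $H_0\gamma o$ are equidistant from $o$, and each is within distance $d(o,\ell)$ of one of these finitely many lines. So $|H_0\gamma o|$ is bounded independently of $\gamma$. The $H_0$-orbit of the image of the vertex $P\in\Gamma$ under $\gamma$ has size
\[[H_0:H_0\cap\gamma H_0\gamma\inv]\leq|H_0\gamma o|\cdot[H_o:H_0].\]
As $ac$ has infinite order, infinitely many vertices of $\Gamma$ have orbits of bounded size. This contradicts Lemma~\ref{orbits}.
\end{proof}

\end{document}
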